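# A universal Thouless criterion for the localization of random band operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** The scaling theory of Anderson localization rests on a postulate of Thouless: a disordered sample whose dimensionless conductance falls below a number of order one is an insulator on all larger scales. We prove this for Gaussian band operators on $\mathbb Z^d$, real or complex. The threshold $g_*$ depends only on the dimension, and not on the bandwidth, the energy or the size of the (large) sample. Consequently, at every energy outside the localized regime, including any mobility edge, the mean conductance with optimal contacts stays above $g_*$ on all large scales. In particular, this holds at a quantum Hall transition. The proof trades part of the disorder for sparse absorbers, and leads to a renormalization inequality with no boundary factor.

## 1 Introduction

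**Band operators.** Let $|x|$ be the sup-norm on $\mathbb Z^d$. We consider Hermitian random matrices $H=(H_{xy})_{x,y\in\mathbb Z^d}$ with $H_{xy}=0$ for $|x-y|>W$. The other entries are Gaussian and independent up to the symmetry. The off-diagonal ones are either all real, or all complex with independent real and imaginary parts of equal variance. Writing $\langle\cdot\rangle$ for the disorder average, we assume that for some $B\ge2$

$$|\langle H_{xy}\rangle|\le B,\qquad B^{-1}\le \operatorname{Var}H_{xy}\le B\qquad(|x-y|\le W).$$

Such a matrix is almost surely essentially self-adjoint, and we put $G(z)=(H-z)^{-1}$. The basic example is the centred complex operator with

$$\langle |H_{xy}|^2\rangle=W^{-d}\,\mathbf 1_{|x-y|\le W}.\tag{1.1}$$

Disertori, Lohmann and Sodin [DLS18] analysed the density of states of a one-dimensional relative of (1.1). As they explain, that quantity is not expected to detect localization. The main questions concern $|G_{xy}|^2$: the localization length for $d\le2$, and the Anderson transition for $d\ge3$.

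Much has been learnt since. For band matrices with $d=1$, the scale $W^2$ has been reached from both sides [YY25, Dro25, FZ26]. Lower bounds on the localization length in higher dimension appear in [DYYY25, LY26]. For the Anderson model with uniform potential, two recent preprints announce pure point spectrum for $d=2$ and absolutely continuous spectrum at weak disorder for $d\ge3$ [OAI26a, OAI26b]. These works describe the phases. We are interested in what distinguishes them, and in what happens at their common boundary.

**Localization criteria.** We say that $E$ belongs to the *localized regime* $\mathcal L$ if there are $C,\xi,\delta>0$ such that

$$\langle|G_{xy}(z)|^{1/4}\rangle\le Ce^{-|x-y|/\xi}\qquad(x,y\in\mathbb Z^d,\ |z-E|<\delta,\ \Im z>0).\tag{1.2}$$

This is the condition of Aizenman and Molchanov [AM93]. See [AW15] for its spectral and dynamical consequences.

The classical finite-volume criteria [FS83, ASFH01, GK04] require the Green function across a box of side $L$ to be smaller than a negative power of $L$, which pays for a sum over the boundary. Outside $\mathcal L$ they give lower bounds that vanish as $L\to\infty$. Thouless [Tho74, Tho77] proposed a criterion with no such power: the conductance of the box, in units of $e^2/h$, should be less than a constant. This is the insulating half of the scaling theory [AALR79], which also predicts a conductance of order one on all scales at the transition.

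**Conductance.** Consider the annulus $A=A(o,L)=\{x:L<|x-o|\le2L\}$, with $L\ge2W$. Its inner and outer boundaries consist of the sites of $A$ within distance $W$ of the inner cube and of the exterior, respectively. A pair of *contacts* is a pair of deterministic matrices $\Sigma_{\rm in},\Sigma_{\rm out}$ supported on these two boundaries, with $\Gamma_\bullet=\Im\Sigma_\bullet\ge0$. The Landauer conductance (cf. [FL81]) is

$$g=4\operatorname{tr}\big(\Gamma_{\rm in}G_A\Gamma_{\rm out}G_A^*\big),\qquad G_A=(H_{AA}-E-\Sigma_{\rm in}-\Sigma_{\rm out})^{-1}.$$

It is the squared Hilbert–Schmidt norm of a block of the unitary matrix $1+2i\Gamma^{1/2}G_A\Gamma^{1/2}$, where $\Gamma=\Gamma_{\rm in}+\Gamma_{\rm out}$. Thus $g$ is at most the rank of either $\Gamma_\bullet$.

Poor contacts make any sample look insulating, so we set

$$g_L(E)=\sup_{o,\ \Sigma_{\rm in},\ \Sigma_{\rm out}}\langle g\rangle .$$

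The contacts may not depend on the disorder. Let $t_L(E)$ be the same supremum over single-channel contacts, those with $\operatorname{rank}\Gamma_\bullet\le1$. Then $t_L\le\min(1,g_L)$.

**Theorem 1.** *For each $d\ge1$ there is $g_*=g_*(d)>0$ with the following property. For all $W,B$ there are $L_0,C$ such that, if $|E|\le B$ and*

$$t_L(E)<g_*\quad\text{for one }L\ge L_0,$$

*then $E\in\mathcal L$, and (1.2) holds with $\xi\le CL\log^6L$. In particular, this conclusion holds if $g_L(E)<g_*$.*

**Theorem 2.** *Let $|E|\le B$.*

1. *If $E\in\mathcal L$, then $g_L(E)$ decays exponentially in $L$.*
2. *If $E\notin\mathcal L$, then $g_L(E)\ge t_L(E)\ge g_*(d)$ for all $L\ge L_0$. Moreover, $t_L(E')\ge g_*/2$ whenever $L_0\le L\le c|E'-E|^{-2/d}$.*

Since $\mathcal L$ is open, the second alternative holds at every mobility edge. There is no energy at which $g_L$ tends to zero slowly. The second alternative does occur in two-dimensional systems with a Hall effect.

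**Theorem 3.** *Let $d=2$, and let $H_0$ be a periodic Hermitian operator of range at most $W$. Suppose that $E_0\notin\operatorname{spec}H_0$ and that $\mathbf 1_{(-\infty,E_0]}(H_0)$ has non-zero Chern number. Let $H=H_0+\lambda H_1$, with $H_1$ as in (1.1). For every sufficiently small $\lambda>0$ there is $E_c<E_0$ such that*

$$\liminf_{L\to\infty}g_L(E_c)\ge g_*(2).$$

Germinet, Klein and Schenker [GKS07] proved dynamical delocalization at the Hall transitions of random Landau Hamiltonians. We are not aware of an earlier scale-independent lower bound on the conductance at such a transition, or at a mobility edge in $\mathbb Z^d$.

*Remark 1.1.* For single-channel contacts $g\le1$. The second alternative therefore gives contacts for which $g\ge g_*/2$ with probability at least $g_*/3$.

*Remark 1.2.* The threshold $g_*$ is universal, but the scale $L_0$ is not. We prove no upper bound on the critical conductance, and we do not show that $\mathcal L\ne\mathbb R$ for (1.1) when $d\ge3$.

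*Remark 1.3.* Below, $C_0$ denotes constants depending only on $d$, whereas $C,c>0$ may also depend on $W$ and $B$. We fix $a=1/4$ and $b=1/8$. The symbol $\delta_L$ stands for any quantity bounded by $C\exp(-cL^{1/5})$.

**Disorder and absorption.** Lloyd [Llo69] observed that averaging a resolvent over a Cauchy potential amounts to making the potential imaginary. A Gaussian band operator contains variables that are nearly of this kind. Eliminating one site produces a rank-one term whose inverse strength has polynomial tails. We use this to replace a sparse random set of sites by absorbers, much like the fictitious probes of [Büt86]. An absorbing shell decouples its two sides, and flux conservation replaces the sum over the boundary.

The outcome is an inequality $h(10L)\le C_0h(L)^2+\delta_L$, of a form familiar from percolation [Kes82]. Dimension-free fractional moment bounds were used for other purposes in [AENSS06, PSSS19].

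**Plan of the paper.** Section 2 defines $h(L)$ and constructs the absorbers. Section 3 compares the models with and without absorbers, and shows that an absorbing shell is opaque. Section 4 proves the renormalization inequality. The theorems are deduced in Section 5.

## 2 Circuits and absorbers

### 2.1 Dissipative matrices

We write $G_{XY}$ for a block of a matrix $G$. A matrix $M$ is *dissipative* if $\Gamma=-\Im M\ge0$. Its inverse $G$ satisfies the Ward identity

$$\Im G=G^*\Gamma G=G\Gamma G^*.\tag{2.1}$$

In particular $\|G_{XX}\|\le1$ if $\Gamma\ge\mathbf 1_X$. If $M=M^0+D$, with $D$ supported on $X\times X$, then

$$G^0=(1+G^0D)G=G(1+DG^0),\qquad G=G^0-G^0TG^0,\quad T=D-DG_{XX}D.\tag{2.2}$$

We recall the usual a priori bound.

**Lemma 2.1.** *Add independent real random variables with densities at most $p_0$ to the diagonal entries of a dissipative matrix on a finite set $X$. Then $\langle\Im G_{vv}\rangle\le\pi p_0$ for $v\in X$, and*

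$$\mathbb P(\|G_{XX}\|>t)\le4\pi p_0|X|/t .$$

*Proof.* As a function of the variable $V$ at $v$, $G_{vv}=(V-\sigma)^{-1}$ with $\Im\sigma\ge0$. This gives the first bound. Let $G'=(M-it^{-1}\mathbf 1_X)^{-1}$. By (2.1), $\langle\|G'_{XX}\|^2\rangle\le\pi p_0|X|t$. By (2.2), $\|G'_{XX}\|\le t/2$ implies $\|G_{XX}\|\le t$. Now apply Chebyshev's inequality. ∎

The same proof applies to $H-z$ in infinite volume when $\Im z>0$.

### 2.2 Circuits

Fix $E$. A *circuit* on $A=A(o,L)$ is a Hermitian matrix $M$, indexed by a finite set $I\sqcup A\sqcup O$, with the following properties.

- $M_{AA}=H_{AA}-E$.
- $I$ is coupled only to itself and to the inner boundary of $A$. Likewise, $O$ is coupled only to itself and to the outer boundary.
- Outside $A\times A$ the entries are deterministic, except that independent standard Cauchy variables are added on the diagonal at two *probes* $x\in I$ and $y\in O$.
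- $M_{II}$ and $M_{OO}$ are almost surely invertible.

Then $G=M^{-1}$ exists almost surely, because $\det M$ is a non-zero polynomial in the diagonal entries on $A$. The same holds for the modified circuits below. Define

$$h(L)=\sup\langle|G_{xy}|^a\rangle,$$

where the supremum is over all $o$ and all circuits on $A(o,L)$.

**Lemma 2.2.** $h(L)\le C_0\,t_L(E)^b$.

*Proof.* As a function of either Cauchy variable $v$, $G_{xy}=\mathrm{const}/(v-\sigma)$ with $\Im\sigma\ge0$. The Cauchy average of $|(i+\sigma)/(v-\sigma)|^a$ is bounded uniformly in $\sigma$. At the cost of a factor $C_0$, we may therefore replace the two Cauchy variables by $-i$, one after the other.

The blocks $M_{II},M_{OO}$ remain invertible, since their determinants are real affine functions of $v$. Eliminating $I$ gives the contact $\Sigma_{\rm in}=M_{AI}M_{II}^{-1}M_{IA}$, and similarly for $O$. By (2.1) these are single-channel contacts, and $g=4|G_{xy}|^2$. Jensen's inequality concludes the proof. ∎

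The next lemma replaces any number of absorbers by one probe. It rests on known properties of the matrix Cauchy distribution [Bro95, Ner02], which we rederive.

**Lemma 2.3.** *Modify the definition of a circuit as follows: there is no probe in $I$, and $M_{II}$ is dissipative and invertible. Then $\langle(\Im G_{yy})^b\rangle\le C_0h(L)$.*

*Proof.* Write $-\Im M=\Theta\Theta^*$, where $\Theta$ has $N\ge1$ columns. Add a site $x$ to $I$, and set $\tilde\Theta=\Theta\oplus1$ and $\tilde G=G\oplus i$. Let $e\in\mathbb C^{N+1}$ be the last basis vector. The matrix $S=1+2i\tilde\Theta^*\tilde G\tilde\Theta$ is unitary, and $Se=-e$.

Let $\mathsf U$ be an independent Haar unitary of size $N+1$. Put $\Phi(\mathsf U)=i(1+\mathsf U)(1-\mathsf U)^{-1}$, and consider the Hermitian matrix

$$\hat M=(\Re M\oplus0)+\tilde\Theta\,\Phi(\mathsf U)\,\tilde\Theta^*.$$

Its inverse is

$$\hat G=\tilde G-2i\tilde G\tilde\Theta(S-\mathsf U)^{-1}\tilde\Theta^*\tilde G .$$

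The vector $\tau=S^{-1}\tilde\Theta^*\tilde G\delta_y$ is orthogonal to $e$, and $\|\tau\|^2=\Im G_{yy}$. With $\Phi'=\Phi(S^{-1}\mathsf U)$ we get

$$\hat G_{xy}=-i\,e^*\Phi'\tau,\qquad \hat G_{xx}=-e^*\Phi'e .$$

Now add a Cauchy variable $v$ at $x$. This divides $\hat G_{xy}$ by $1+v\hat G_{xx}$. Since $S^{-1}\mathsf U$ is Haar distributed, the average over $\mathsf U$ and $v$ of the $a$-th power of the modulus of the resulting entry equals

$$(\Im G_{yy})^b\,\big\langle|\Phi_{12}/(1-v\Phi_{11})|^a\big\rangle .$$

The last factor is positive and does not depend on $N$. Indeed, in block notation the upper $2\times2$ corner of $\Phi(\mathsf U)$ is $\Phi\big(\mathsf U_{11}+\mathsf U_{12}(1-\mathsf U_{22})^{-1}\mathsf U_{21}\big)$. The argument is a unitary matrix whose law is invariant under left multiplication by $U(2)$, so it is Haar distributed.

For almost every fixed $\mathsf U$ we have constructed a circuit, and the lemma follows. ∎

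### 2.3 Opening a cell

Put $\ell=2W+1$. The *cells* $Q_w=\{u:|u-w|\le W\}$, $w\in\ell\mathbb Z^d$, tile the lattice. Let $Q_w'=Q_w\setminus\{w\}$, and define

$$\mathbf h_w=(H_{uw})_{u\in Q'_w},\qquad\chi_w=\frac{\mathbf h_w}{\|\mathbf h_w\|},\qquad\zeta_w=\frac{H_{ww}-E}{\|\mathbf h_w\|^2}.$$

Suppose that the cell lies in $A$, away from its boundaries. By the Schur complement formula, we may delete the centre $w$ and add

$$-\chi_w\chi_w^*/\zeta_w\tag{2.3}$$

to the block $Q_w'\times Q_w'$, without changing the remaining entries of $G$. The *variables of the cell* are $\chi_w$, $\zeta_w$ and the diagonal matrix $V=(H_{uu})_{u\in Q_w'}$. The pairs $(\chi_w,\zeta_w)$ are independent of one another and of all the remaining entries.

Let $n$ be the real dimension of the space in which $\mathbf h_w$ takes values. The law of $\chi$ has a bounded density on the sphere. Given $\chi$, the radius $r=\|\mathbf h_w\|$ has bounded moments, and its density $\rho(r|\chi)$ is at least $cr^{n-1}$ on $[0,1]$. If $p$ is the density of $H_{ww}$, the conditional density of $\zeta$ is

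$$q(\zeta|\chi)=\int r^2p(E+r^2\zeta)\rho(r|\chi)\,dr.$$

Restricting to $r^2\le(1+|\zeta|)^{-1}$ for the lower bound, we find

$$q(\zeta|\chi)\ge c(1+|\zeta|)^{-(n+2)/2},\qquad q+|\partial_\zeta q|\le C.\tag{2.4}$$

Let $\gamma(\zeta)=\pi^{-1}(1+\zeta^2)^{-1}$. For $R\ge3$, obtain $\gamma_R$ from $\gamma$ by removing the mass outside $[-R,R]$ and spreading it uniformly over $[2,3]$. Then $\gamma_R\le\mathbf 1_{[-R,R]}$. The difference $\gamma-\gamma_R$ is supported in $\{|\zeta|\ge2\}$, has integral zero, and has $L^1$ norm at most $2/R$.

Set $\kappa=1/(n+2)$ and $R(t)=t^{-\kappa}$, and define

$$\nu_s(d\zeta|\chi)=\Big(q(\zeta|\chi)-\int_0^s\gamma_{R(t)}(\zeta)\,dt\Big)d\zeta+s\,\delta_{-i}(d\zeta).\tag{2.5}$$

The integral in (2.5) is at most $\min(s,|\zeta|^{-n-2})\le\sqrt s\,\min(1,|\zeta|^{-(n+2)/2})$. By (2.4), $\nu_s$ is a probability measure for $s\le c$. Its density is bounded and Lipschitz on $(-2,2)$.

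Given a set $\mathcal S$ of cells, we delete their centres. We write $\langle\cdot\rangle_s$ for the average in which their $\zeta$'s have the conditional law $\nu_s$, so that $\langle\cdot\rangle_0=\langle\cdot\rangle$. A cell with $\zeta=-i$ is called *open*. Its term (2.3) equals $-i\chi\chi^*$. For a probe $p$, (2.1) gives

$$\sum_{w\ \rm open}|\chi_w^*G_{Q_w'p}|^2=\sum_{w\ \rm open}|G_{pQ_w'}\chi_w|^2=\Im G_{pp}.\tag{2.6}$$

### 2.4 Some local estimates

Fix a cell of $\mathcal S$, and write $Q'=Q'_w$. Let $\langle\cdot\rangle_w$ be the average over its variables with all the others fixed. In this subsection we allow $M$ to be replaced by $M-i\eta$, $\eta\ge0$.

Let $G^1$ be the inverse with the term (2.3) of this cell omitted. Let $G^0$ be the inverse when, in addition, $V$ is replaced by $-i$. Then $G^0$ does not depend on the variables of the cell, and $\|G^0_{Q'Q'}\|\le1$. Formula (2.2) holds with $D=V+i-\chi\chi^*/\zeta$. Also

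$$G=G^1+\frac{G^1\chi\chi^*G^1}{\zeta-\sigma},\qquad\sigma=\chi^*G^1\chi,\quad\Im\sigma\ge0.\tag{2.7}$$

For a probe $p$ put $\psi=G_{Q'p}$, and define $\psi^0,\psi^1$ in the same way.

**Lemma 2.4.** *Let $0<\alpha<1$.*

*(a) For fixed $\chi$ and $|\zeta|\ge1$, the average of $\|T\|^\alpha$ over $V$ is at most $C_\alpha$. Furthermore, $\langle\|\psi\|^\alpha\rangle_w\le C_\alpha\|\psi^0\|^\alpha$.*

*(b) With probability at least $cs$ in the variables of the cell, the cell is open and*

$$\|T\|\le C,\qquad|\chi^*G_{Q'p}|\ge c\|G^0_{Q'p}\|,\qquad|G_{pQ'}\chi|\ge c\|G^0_{pQ'}\|.$$

*This can be required simultaneously for two probes, in one circuit or in two circuits that share the variables of the cell.*

*(c) If $\eta>0$, then $\|\langle\psi\rangle_w\|+\|\langle D\psi\rangle_w\|\le C\|\psi^0\|$.*

*Proof.* (a) The first claim follows from Lemma 2.1 and Hölder's inequality. For the second, use also $\psi=(1-G_{Q'Q'}D)\psi^0$ and $\langle|\zeta|^{-\alpha}\rangle_w\le C_\alpha$.

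(b) By Lemma 2.1, $\|V\|+\|G^1_{Q'Q'}\|\le C$ in each circuit, with probability at least $1/2$. On this event (2.2) gives $\|\psi^0\|\le C\|\psi^1\|$.

The vector $\chi$ is independent of $V$ and has a bounded density. Hence $|\chi^*\psi^1|\ge c\|\psi^1\|$ with conditional probability at least $9/10$. The same holds for each of the four columns and rows concerned.

Given all this, $\zeta=-i$ with probability $s$. In that case (2.7) shows that $G_{Q'Q'}$, and hence $T$, is bounded. It also gives $\chi^*\psi=\chi^*\psi^1/(1-i\sigma)$, with $|\sigma|\le C$.

(c) The vector $D\psi$ is holomorphic in each entry of $V$ in the lower half-plane. It is polynomially bounded there, uniformly in $\zeta$, because $\|G\|\le1/\eta$ and $D\psi$ can be read off from the equation $MG\delta_p=\delta_p$. We may therefore shift $V$ to $V-i$, which multiplies the modulus of the Gaussian density by at most $C$.

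After the shift $\|G^1_{Q'Q'}\|\le1$. Thus $|\sigma|\le1$ and $\|\psi^1\|\le(1+\|V\|)\|\psi^0\|$. By (2.7),

$$D\psi=V\psi^1+(VG^1_{Q'Q'}\chi-\chi)\frac{\chi^*\psi^1}{\zeta-\sigma}.$$

The Stieltjes transform of $\nu_s$ is bounded on the upper half of the unit disc, since the density is Lipschitz on $(-2,2)$. This bounds $\langle D\psi\rangle_w$. Finally, $\psi=\psi^0-G^0_{Q'Q'}D\psi$. ∎

## 3 Analysis of the opened circuit

Throughout this section the circuit lives on an annulus of size $10L$, and $L$ is large.

### 3.1 Comparison with the original model

Let $K$ be a $2\times2$ matrix with $\Im K\ge0$, and put $\varepsilon_p=\Im K_{pp}$. For $\Im u\ge0$ let $\phi_\alpha(u)=\Re(-iu)^\alpha$. This function is harmonic, and $\frac12|u|^\alpha\le\phi_\alpha(u)\le|u|^\alpha$ for $\alpha\in\{a,b\}$. Define

$$U_1(K)=\inf_{\varrho>0,\,k\in\mathbb R}\ \sum_{\omega^4=1}\phi_a\Big(\varrho K_{11}+\varrho^{-1}K_{22}+\tfrac12(\omega K_{12}+\bar\omega K_{21})-k\Big),$$

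$$U_2(K)=\inf_{k\in\mathbb R}\big[\phi_b(K_{11}-k)+\phi_b(K_{22}-k)\big],\qquad U_3(K)=\phi_b(K_{11}-k).$$

In $U_3$, $k$ is a real random variable with $\langle|k|^b\rangle<\infty$, independent of the variables of the cells of $\mathcal S$. We have

$$C_0^{-1}|K_{12}|^a\le U_1\le C_0\big[(\varepsilon_1\varepsilon_2)^b+|K_{12}|^a+|K_{21}|^a\big],\tag{3.1}$$

$$C_0^{-1}|K_{11}-K_{22}|^b\le U_2\le C_0\big[\varepsilon_1^b+|K_{11}-K_{22}|^b\big].\tag{3.2}$$

For the lower bound in (3.1), note that the four arguments, summed with weights $\bar\omega$, give $2K_{12}$. For the upper bound take $\varrho=\sqrt{\varepsilon_2/\varepsilon_1}$ (or a limit) and $k=\Re(\varrho K_{11}+\varrho^{-1}K_{22})$. For (3.2) use the triangle inequality and $k=\Re K_{11}$.

We apply these functionals in two situations. In the first, $K$ is the block of $G$ on the two probes. In the second, $K=\operatorname{diag}(G_{xx},G'_{xx})$ for two circuits that share the variables of the cells of $\mathcal S$.

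**Proposition 3.1.** *Let $s=L^{-1/2}$ and $L\ge L_0$. Then*

$$\langle U_j(K)\rangle_0\le2\langle U_j(K)\rangle_s\quad(j=1,2),\qquad\langle U_3(K)\rangle_s\le2\langle U_3(K)\rangle_0 .$$

*Proof.* Let $U$ be one of the three functionals. Each argument of $\phi_\alpha$ has the form $u=\operatorname{tr}\Lambda K-k$, with $\Lambda\ge0$ and $|\Lambda_{12}|^2\le\Lambda_{11}\Lambda_{22}/4$. This has two consequences.

First, by (2.7), $u$ is a rational function of each $\zeta_w$. It is bounded at infinity, and $\Im u\ge0$ for $\Im\zeta_w<0$. Its real poles, if any, are simple. Since $\alpha<1$, $\phi_\alpha(u)$ is the Poisson integral of its boundary values. Taking sums and infima, we obtain

$$U|_{\zeta_w=-i}\ \ge\ \int U\,\gamma(\zeta_w)\,d\zeta_w,\qquad\text{with equality for }U_3.\tag{3.3}$$

Second, let $\theta\in[1/4,1)$ and $\Im K'\ge0$. Then

$$|K'_{pq}-K_{pq}|\le\tau\sqrt{\varepsilon_p\varepsilon_q}\ \text{ for all }p,q\quad\Longrightarrow\quad|U(K')-U(K)|\le C_0\tau^\theta\,U(K).\tag{3.4}$$

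Indeed, $\Lambda\ge\frac12\operatorname{diag}\Lambda$, so $|u|\ge\frac12(\Lambda_{11}\varepsilon_1+\Lambda_{22}\varepsilon_2)$ and $|u'-u|\le3\tau|u|$. Hence $|\phi_\alpha(u')-\phi_\alpha(u)|\le C_0\min(\tau,\tau^\alpha)\phi_\alpha(u)$. Such a relative bound passes to sums and infima.

We choose $\theta=1-\kappa/(4d)$ and let $\Psi(s)=\langle U\rangle_s$. By Lemma 2.1 at the probes, the conditional average of $U$ given all the $(\chi_w,\zeta_w)$ is bounded. So $\Psi$ is Lipschitz. By (2.5) and (3.3), for almost every $s$,

$$\Psi'(s)\ge\sum_{w}\Big\langle\int U\cdot(\gamma-\gamma_{R(s)})(\zeta_w)\,d\zeta_w\Big\rangle_s,\tag{3.5}$$

with equality for $U_3$.

*The error from one cell.* Fix $w$, and let $K^0$ and $\varepsilon_p^0$ be computed from $G^0$. Define

$$f_w^0=\max_p\frac{\max(\|G^0_{Q'p}\|^2,\|G^0_{pQ'}\|^2)}{\varepsilon_p^0},\qquad f_w=\mathbf 1_{w\ \rm open}\max_p\frac{\max(|\chi^*G_{Q'p}|^2,|G_{pQ'}\chi|^2)}{\varepsilon_p},$$

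with $0/0=0$. In the second situation, $p$ also labels the circuit. By (2.1) and (2.6), $f_w^0\le1$ and $\sum_wf_w\le4$.

By (2.2), $|K_{pq}-K^0_{pq}|\le\|T\|f_w^0\sqrt{\varepsilon_p^0\varepsilon_q^0}$. Since $\gamma-\gamma_R$ has integral zero, we may subtract $U(K^0)$ from $U$ in (3.5). By (3.4) and Lemma 2.4(a), the modulus of the $w$-th term is at most

$$\frac C{R(s)}\big\langle(f_w^0)^\theta\,U(K^0)\big\rangle_s.\tag{3.6}$$

*Summation over the cells.* On the event of Lemma 2.4(b) we have $\varepsilon_p\le C\varepsilon_p^0$, and hence $f_w\ge cf^0_w$. On the same event,

$$|K_{pq}-K^0_{pq}|\le C\|G^0_{pQ'}\|\,\|G^0_{Q'q}\|\le C|G_{pQ'}\chi|\,|\chi^*G_{Q'q}|\le C\sqrt{\varepsilon_p\varepsilon_q}.$$

So $U(K^0)\le CU(K)$ by (3.4). The event has probability at least $cs$, which gives

$$(f_w^0)^\theta\,U(K^0)\le Cs^{-1}\big\langle f_w^\theta\,U(K)\big\rangle_w .$$

There are at most $CL^d$ cells, so $\sum_wf_w^\theta\le CL^{d(1-\theta)}=CL^{\kappa/4}$. Summing (3.6), we obtain

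$$\Psi'(s)\ge-Cs^{\kappa-1}L^{\kappa/4}\,\Psi(s).$$

For $U_3$, $|\Psi'|$ is at most $Cs^{\kappa-1}L^{\kappa/4}\Psi$. The integral of this coefficient over $[0,L^{-1/2}]$ is $CL^{-\kappa/4}$. Grönwall's inequality completes the proof. ∎

### 3.2 Absorbing shells

For $o\in\ell\mathbb Z^d$, a *layer* about $o$ is the union of the cells with a given value of $|w-o|>0$. A *shell* is a union of $m\ge L/(5\ell)$ consecutive layers, contained in the annulus and disjoint from its boundaries. A shell separates the rest of the circuit into two sides.

Let $\mathcal S$ be a shell and $x$ a probe. Number the layers $Y_1,\dots,Y_m$ starting from the side of $x$, with the centres deleted. Call the two sides $Y_0\ni x$ and $Y_{m+1}$, and put $X_j=Y_0\cup\dots\cup Y_j$. Only equal or adjacent $Y_j$ are coupled.

**Proposition 3.2.** *Let $s=L^{-1/2}$ and $m/4\le j\le3m/4$.*

1. *If the other probe $y$ lies in $Y_{m+1}$, then $\langle|G_{xy}|^a+|G_{yx}|^a\rangle_s\le\delta_L$.*
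2. *Obtain $G'$ by resampling some variables that do not occur in the rows indexed by $X_j$. Then $\langle|G_{xx}-G'_{xx}|^a\rangle_s\le\delta_L$.*

*Proof.* We first show that

$$\langle|G_{vx}|^{3/4}+|G_{xv}|^{3/4}\rangle_s\le\delta_L,\qquad v\in Y_j\cup Y_{j+1}.\tag{3.7}$$

By transposition it suffices to treat $G_{vx}$. Condition on the entries $H_{uv}$ between distinct non-central sites of the shell. Outside an event of probability $\delta_L$, they are all bounded by $L^{1/10}$. By Lemma 2.1 the exceptional event contributes $\delta_L$, so we assume this bound. We also replace $M$ by $M-i\eta$ with $0<\eta\le1$. At the end we let $\eta\to0$, using Fatou's lemma.

Let $\psi=G\delta_x$ now denote the whole column, and let $\Gamma=-\Im M$. Define

$$P_k=\langle\psi^*\mathbf 1_{Y_k}\Gamma\psi\rangle_s,\qquad J_k=\sum_{k'>k}P_{k'}.$$

Averaging over the Cauchy variable at $x$ gives $J_0\le\langle\Im G_{xx}\rangle_s\le1$. Write $\psi_w^0$ for the vector $\psi^0$ of the cell $Q_w$. By Lemma 2.4(b),

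$$\sum_{Q'_w\subset Y_k}\langle\|\psi_w^0\|^2\rangle_s\le Cs^{-1}P_k,\qquad1\le k\le m.\tag{3.8}$$

Fix $k\le m-2$ and let $X=X_k$. The current out of $X$ is

$$\mathcal J(\psi)=\Im\,\psi^*\mathbf 1_{X^c}M\mathbf 1_X\psi .$$

The rows of $M\psi=\delta_x$ indexed by $X^c$ give $\langle\mathcal J(\psi)\rangle_s=J_k$. The rows indexed by $X$ give

$$\mathcal J(\psi)=\Im\psi_x-\psi^*\mathbf 1_X\Gamma\psi.\tag{3.9}$$

Let $\hat\psi$ be the average of $\psi$ over the variables of the cells in $Y_{k+1}\cup Y_{k+2}$. These variables do not occur in the rows indexed by $X$, so (3.9) also holds for $\hat\psi$. Its right-hand side is concave. Therefore

$$J_k\le\langle\mathcal J(\hat\psi)\rangle_s\le\sum_{u\in Y_{k+1}}\big\langle|\hat\psi_u|\,|(M\mathbf 1_X\hat\psi)_u|\big\rangle_s .$$

For $u\in Q'_w\subset Y_{k+1}$, the $u$-th row of the equation reads

$$(M\mathbf 1_X\psi)_u=-(D_w\psi)_u+(E+i\eta+i)\psi_u-\sum_{v\in Y_{k+1}\cup Y_{k+2},\ v\ne u}H_{uv}\psi_v .$$

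Average this identity, and apply Lemma 2.4(c) to each term in its own cell. The Cauchy–Schwarz inequality and (3.8) yield

$$J_k\le CL^{1/10}\sum_{Q'_w\subset Y_{k+1}\cup Y_{k+2}}\langle\|\psi^0_w\|^2\rangle_s\le CL^{3/5}(J_k-J_{k+2}).$$

Thus $J_{k+2}\le(1-cL^{-3/5})J_k$, and $J_{j-1}\le e^{-cL^{2/5}}$. Together with (3.8) and Lemma 2.4(a), this proves (3.7).

Now let $X=X_j$, and let $M'$ have the same rows as $M$ in $X$. Then

$$G\mathbf 1_X-\mathbf 1_XG'=G\,[\mathbf 1_X,M]\,G'.\tag{3.10}$$

The commutator has at most $CL^d$ non-zero entries. They are of the form $\pm H_{uv}$ and join $Y_j$ to $Y_{j+1}$.

For the first claim take $M'=M$ and the entries $(x,y)$ and $(y,x)$ of (3.10). For the second take the entry $(x,x)$. Each term on the right is a product of three factors. One is bounded by (3.7), one is Gaussian, and one is bounded by Lemma 2.1. Since $3a=3/4$, Hölder's inequality gives both claims. ∎

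## 4 The renormalization inequality

**Proposition 4.1.** *For $L\ge L_0$,*

$$h(10L)\le C_0\,h(L)^2+\delta_L .$$

*Proof.* Take a circuit on $A(o,10L)$ with probes $x,y$, and let $s=L^{-1/2}$. Let $o'$ be the centre of the cell containing $o$. Let $\mathcal S$ be the shell of cells with $14L\le|w-o'|\le15L$.

*Step 1: the two sides in series.* Put $f_p=(\Im G_{pp})^b$. By (3.1), Proposition 3.1 and part 1 of Proposition 3.2,

$$\langle|G_{xy}|^a\rangle\le C_0\langle f_xf_y\rangle_s+\delta_L .$$

Obtain $f_x'$ from $f_x$ by resampling all the variables that do not occur in the rows indexed by $X_{\lceil m/3\rceil}$. Define $f_y'$ in the same way from the side of $y$, using fresh copies. Then $f_x'$ and $f_y'$ are independent, and $f'_p$ has the law of $f_p$.

Part 2 of Proposition 3.2 gives $\langle|f_p-f_p'|^2\rangle_s\le\delta_L$, and Lemma 2.1 gives $\langle f_p^2\rangle_s\le C_0$. Hence

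$$\langle|G_{xy}|^a\rangle\le C_0\langle f_x\rangle_s\langle f_y\rangle_s+\delta_L.\tag{4.1}$$

It remains to prove that $\langle f_x\rangle_s\le C_0h(L)+\delta_L$. The argument for $y$ is identical.

*Step 2: closing the shell.* Let $G'$ belong to the unopened circuit with the variables of the cells of $\mathcal S$ resampled. The number $k=G'_{xx}$ is real. Proposition 3.1 for $U_3$ gives

$$\langle f_x\rangle_s\le2\langle U_3\rangle_s\le4\langle|G_{xx}-G'_{xx}|^b\rangle .$$

*Step 3: dividing the shell.* Split the cells of $\mathcal S$ into at most $C_0$ groups, so that the centres in each group form a set of diameter at most $L/4$. Let $G^{(i)}$ be obtained by resampling only the $i$-th group. Resampling the groups one after another, and using $|u+v|^b\le|u|^b+|v|^b$, we find

$$\langle|G_{xx}-G'_{xx}|^b\rangle\le\sum_i\langle|G_{xx}-G_{xx}^{(i)}|^b\rangle .$$

*Step 4: screening one group.* Let $o_i$ be a centre from the $i$-th group. Let $\mathcal S_i$ be the shell of cells with $L/2\le|w-o_i|\le3L/4$. It separates the group from $x$, and its variables are shared by $G$ and $G^{(i)}$. Write $\langle\cdot\rangle_{s,i}$ for the average in which only $\mathcal S_i$ is opened. By (3.2), Proposition 3.1 and part 2 of Proposition 3.2,

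$$\langle|G_{xx}-G^{(i)}_{xx}|^b\rangle\le C_0\langle(\Im G_{xx})^b\rangle_{s,i}+\delta_L .$$

*Step 5: return to the smaller scale.* The annulus $A_i=A(o_i,L)$ and its inner cube lie inside $A(o,10L)$, away from its boundaries. All the absorbers now lie in that inner cube. Both original probes lie in the exterior of $A_i$.

Condition on everything except the entries in $A_i\times A_i$ and the Cauchy variable at $x$. Almost surely we are then in the setting of Lemma 2.3, with $x$ as the outer probe. Thus $\langle(\Im G_{xx})^b\rangle_{s,i}\le C_0h(L)$.

Steps 2–5 give the required bound on $\langle f_x\rangle_s$. Insert it in (4.1), and recall that $h(L)\le C_0$ by Lemma 2.2. ∎

## 5 Proof of the theorems

### 5.1 A criterion with polynomial losses

Proposition 4.1 will give stretched exponential decay. We upgrade it by an inequality of the type used in [ASFH01], in a form that allows unbounded hopping.

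Let $r\ge2W$, $F=\{u:r<|u-o|\le r+2W\}$ and $|z|\le B+1$. Replace the block $F\times F$ of $H-z$ by $-i$ times the identity, and call the inverse $G^F$. Then (2.2) holds with $D=H_{FF}-z+i$, and $\|G^F_{FF}\|\le1$. The new matrix does not couple $\{|u-o|\le r+W\}$ to its complement. Below, $Z=(Br)^{k}$ with $k=k(d,W)$ sufficiently large.

**Lemma 5.1.** *For $\Im z>0$ and $|y-o|>r+2W$,*

$$\langle|G_{oy}|^a\rangle\le Z\,\langle\|G^F_{oF}\|^a\rangle\max_{v\in F}\langle|G_{vy}|^a\rangle,\tag{5.1}$$

$$\langle\|G^F_{oF}\|^a\rangle\le Z\max_{v\in F}\langle|G_{ov}|^a\rangle.\tag{5.2}$$

*Inequality (5.2) also holds for real $z$, if $G$ is the Green function of the cube $\{|u-o|\le r+2W\}$.*

*Proof.* By (2.2), $\|G^F_{oF}\|\le(1+\|D\|)\|G_{oF}\|$. The left-hand side is independent of $D$. With probability at least $1/2$, $\|D\|$ is bounded by a fixed power of $Br$. This proves (5.2), and the corresponding bound for $G^F_{Fy}$.

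Next, $G_{oy}=-G^F_{oF}TG^F_{Fy}$. The outer factors are independent of each other and of $H_{FF}$. By Lemma 2.1, the average of $\|T\|^a$ over $H_{FF}$ is bounded by a power of $Br$. This proves (5.1). ∎

### 5.2 Proof of Theorem 1

Let $C_0$ be the constant of Proposition 4.1. By Lemma 2.2 we can choose $g_*=g_*(d)$ so that $t_L(E)<g_*$ implies $h(L)\le(2eC_0)^{-1}$. Put $L_k=10^kL$. For $L\ge L_0$,

$$\delta_{L_k}\le(4C_0)^{-1}\exp(-10^{(k+1)/6})\qquad(k\ge0).$$

Since $10^{1/6}<2$, Proposition 4.1 and induction give

$$h(L_k)\le(2C_0)^{-1}\exp(-10^{k/6}).$$

Apply Lemma 5.1 with $r=2L_k$. The cube $\{|u-o|\le r+2W\}$ consists of $A(o,L_k)$, its inner cube, and $F$. A Gaussian density is bounded by a multiple of the Cauchy density. After conditioning, we may therefore regard the cube as a circuit with probes $o$ and $v\in F$, at the cost of a factor $C$. By (5.2),

$$Z\langle\|G^F_{oF}(E)\|^a\rangle\le CZ^2h(L_k).$$

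The right-hand side is at most $1/4$ for some $k$ with $L_k\le CL\log^6L$. Fix this $k$.

The vector $G^F_{oF}(z)$ is computed from a finite matrix. The resolvent identity, Lemma 2.1 and Hölder's inequality give

$$\langle\|G^F_{oF}(z)-G^F_{oF}(E)\|^a\rangle\le C(r)|z-E|^a,$$

uniformly in $o$. For $z$ close to $E$, (5.1) thus becomes

$$\langle|G_{oy}|^a\rangle\le\tfrac12\max_{v\in F}\langle|G_{vy}|^a\rangle .$$

Iterating, and bounding the last factor by Lemma 2.1, we obtain (1.2) with $\xi\le Cr$. ∎

### 5.3 Proof of Theorem 2

*The case $E\in\mathcal L$.* Let $F_1,F_2\subset A(o,L)$ be the sets $F$ with $r=\lfloor5L/4\rfloor$ and $r=\lfloor7L/4\rfloor$. Let $N(z)$ be the $F_1\times F_2$ block of the inverse when the replacement is made on both sets. It depends only on the finite region between them. Two applications of (2.2) give

$$\|N(z)\|\le(1+\|D_1\|)(1+\|D_2\|)\,\|G_{F_1F_2}(z)\|.$$

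Argue as for (5.2), use (1.2), and let $z\to E$. This gives $\langle\|N(E)\|^a\rangle\le Ce^{-cL}$, where the constants may now depend on $E$.

Attach arbitrary contacts. Expanding by (2.2), first in $D_1$ and then in $D_2$, we get

$$\Gamma_{\rm in}^{1/2}G_A\Gamma_{\rm out}^{1/2}=\big(\Gamma_{\rm in}^{1/2}G_A\mathbf 1_{F_1}\big)\,D_1N(E)D_2\,\big(\mathbf 1_{F_2}G_A^{F_1}\Gamma_{\rm out}^{1/2}\big).$$

By (2.1) and Lemma 2.1, the squared Hilbert–Schmidt norm of each bracket has mean at most $CL^d$, uniformly in the contacts. Hölder's inequality gives $\langle g^\alpha\rangle\le Ce^{-cL}$ for a small $\alpha>0$. Since $g\le|A|$, the same kind of bound holds for $\langle g\rangle$.

*The case $E\notin\mathcal L$.* The bound $t_L(E)\ge g_*$ is the contrapositive of Theorem 1. For the last claim we use the argument of [CCFS86]. Replacing $E$ by $E'$ is the same as shifting the diagonal entries on $A$. This changes their joint law by at most $C|E-E'|L^{d/2}$ in total variation. For single-channel contacts $0\le g\le1$, so

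$$|t_L(E')-t_L(E)|\le C|E-E'|L^{d/2}.\qquad∎$$

### 5.4 Proof of Theorem 3

By Theorem 2 it suffices to find $E_c<E_0$ outside $\mathcal L$. We adapt the topological argument of [BES94, AG98, GKS07] to unbounded hopping.

We use the following result of [BES94, AG98]. Let $P$ be a random projection on $\ell^2(\mathbb Z^2)$, ergodic under a lattice of translations. Suppose that $\sum_y|x-y|\langle|P_{xy}|^3\rangle^{1/3}<\infty$ for each $x$. Then its Chern number, the mean trace per site of $2\pi iP[[x_1,P],[x_2,P]]$, is an integer.

We take $P=\mathbf 1_{(-\infty,E]}(H)$. Call a family of pairs $(H,E)$ *regular* if $\langle|P_{xy}|\rangle$ decays faster than any power of $|x-y|$, uniformly in the family. A given $E$ is almost surely not an eigenvalue, by Lemma 2.1. Strong resolvent convergence and dominated convergence then show that the Chern number is continuous in $(\lambda,E)$ along a regular family. It is therefore constant along any regular path.

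For $x\ne y$ we have

$$|P_{xy}|\le\frac1{2\pi}\int|G_{xy}(E+i\eta)|\,d\eta,\qquad|G_{xy}(E+i\eta)|\le\min\Big(\frac1{|\eta|},\frac{\|(H-E)\delta_y\|}{\eta^2}\Big).$$

For bounded $E$ and $\lambda$, regularity thus follows if $\sup_{\eta>0}\langle|G_{xy}(E+i\eta)|^a\rangle$ decays faster than any power, uniformly in the family.

To bound this quantity, let $\tilde H$ be obtained by setting $H_1$ to zero outside the cube of radius $r$ about $x$. We use $G=\tilde G-\tilde G(H-\tilde H)G$. If the entries of $\tilde H$ are bounded by $\mu\ge1$ and $\operatorname{dist}(z,\operatorname{spec}\tilde H)\ge\delta$, with $\delta\le1$, the Combes–Thomas estimate [AW15] gives

$$|\tilde G_{xu}|\le2\delta^{-1}e^{-c\delta|x-u|/\mu}.$$

*Away from the real axis.* Let $\Im z\ge\delta$. Take $r=|x-y|$ and $\mu=\sqrt r$, and use $\|G\|\le1/\delta$. This gives decay faster than any power, uniformly in $\Re z$ and $\lambda\le1$.

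*In the gap.* Let $\Re z=E_0$ and $0<\Im z\le1$, and take $r=\lambda^{-2}$. For small $\lambda$, outside an event of probability $e^{-c/\lambda^2}$, we have $\|\tilde H-H_0\|\le\frac12\operatorname{dist}(E_0,\operatorname{spec}H_0)$. The bounds of Lemma 2.1 are polynomial in $1/\lambda$. Hence

$$\langle|G_{xy}|^a\rangle\le Ce^{-c|x-y|}\qquad(|x-y|\le\lambda^{-2}),$$

with constants independent of $\lambda$. For larger distances, iterate Lemma 5.1 with radius $\lfloor1/\lambda\rfloor$. Here $Z\le\lambda^{-C}$, so each step gains a factor $e^{-c/\lambda}$. The exponential bound therefore holds for all $x,y$.

Consequently the family $\{(H_0+\lambda'H_1,E_0):0\le\lambda'\le\lambda\}$ is regular for small $\lambda$. So $H$ has non-zero Chern number at $E_0$. Also $E_0\in\mathcal L$, by the continuity argument of Section 5.2.

For $E\le-E_1$ with $E_1$ large, the same estimates apply to

$$(H-E)/|E|=(1+H_0/|E|)+(\lambda/|E|)H_1$$

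at energy zero. These energies thus form a regular family. Their Chern number is zero, since $P\to0$ strongly as $E\to-\infty$.

Suppose that $[-E_1,E_0]\subset\mathcal L$. By compactness, (1.2) and the estimate away from the real axis, this interval would also be a regular family. The Chern numbers at its endpoints would then agree, a contradiction. ∎
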